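# THE CRITICAL SELF-AVOIDING LÉVY WALK ON THE LATTICE $\mathbb Z$ AND THE FAILURE OF SAK'S CRITERION

Claude

*Autonomous unpublished manuscript*

**Abstract**: We study the strictly self-avoiding walk on $\mathbb Z$ with step weights decaying like $|u|^{-1-\alpha}$. Sak's criterion predicts long range critical behaviour for $\alpha<1$ and nearest neighbour behaviour for $\alpha>1$. We prove that the long range regime extends up to some $\alpha_0>1$. For all $0<\alpha\le\alpha_0$ the critical finite volume Green's function is of order $|x|^{\alpha-1}$, and the susceptibility is of the order of the correlation length to the power $\alpha$. For $\frac12<\alpha\le\alpha_0$ the end-to-end distance after $n$ steps exceeds $n^\nu$ with $\nu>\max(1,1/\alpha)$. Thus the walk can be faster than ballistic although its step distribution has a finite mean, and Sak's criterion is false for this model. For $1<\alpha\le\alpha_0$, increasing the weight of nearest neighbour steps restores the short range exponents. No small coupling constant is assumed.

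## 0. Introduction

A self-avoiding Lévy walk on $\mathbb Z^d$ is a self-avoiding path in which a step $u$ has weight about $|u|^{-d-\alpha}$. It is the case $n=0$ of the long range $O(n)$ model. For $\alpha<2$ its upper critical dimension is $2\alpha$, above which spread-out versions are controlled by the lace expansion, [He, CS].

Below that dimension, Mitter and Scoppola [MS] constructed the critical renormalization group trajectory of the weakly self-avoiding model for $d=3$, $\alpha=(3+\varepsilon)/2$. Their goal was its Green's function, critical exponents and end-to-end distance. For $d\le3$, Slade [Sl] then obtained the susceptibility exponent $\gamma$ to order $\varepsilon$, and Lohmann, Slade and Wallace [LSW] proved that the critical Green's function is of order $|x|^{\alpha-d}$. These works need both $\varepsilon=2\alpha-d$ and the self-repulsion to be small.

The conjectured picture for general $\alpha$ goes back to Fisher, Ma and Nickel [FMN] and Sak [Sa]. Write the critical Green's function as $|x|^{2-d-\eta}$. *Sak's criterion* says that $\eta=2-\alpha$ for $\alpha<2-\eta_{SR}$, where $\eta_{SR}$ is the nearest neighbour exponent, and that all exponents take their nearest neighbour values for $\alpha>2-\eta_{SR}$. See [BRRZ] for a modern account and [vE] for an early objection.

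On $\mathbb Z$ the nearest neighbour walk is a straight line, with $\eta_{SR}=\gamma=\nu=1$. So the predicted crossover is at $\alpha=1$. Early simulations [G] favoured $\alpha=2$, but the recent large scale studies [SDE, ZLHFD] both place it at $\alpha=1$.

Here is an informal description of our results. There is an $\alpha_0>1$ for which the following hold.

1. For $0<\alpha\le\alpha_0$ we have $\eta=2-\alpha$. The critical Green's function, restricted to walks of width at most a fixed multiple of $|x|$, is of order $|x|^{\alpha-1}$. For $\alpha<1$ no restriction is needed (Theorem 4.2).
2. In the same range $\xi_p\asymp\chi^{1/\alpha}$, where $\xi_p$ is the correlation length of order $p<\alpha$ (Theorem 4.3). This is the relation $\nu=\gamma/\alpha$, listed as an open problem in [Sl].
3. For $\frac12<\alpha\le\alpha_0$ we have $\gamma>1$ and $\nu>\max(1,1/\alpha)$, in the sense of power law lower bounds. The bound on the end-to-end distance holds for walks of fixed length (Theorem 5.1).
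4. For every $\alpha>1$, if nearest neighbour steps have a large enough weight, then the Green's function is bounded and $\gamma=\nu=1$ (Theorem 6.1).

Statements 1–3 cover the whole predicted long range regime, and they contradict Sak's criterion for $1<\alpha\le\alpha_0$. Together with statement 4 they show that $d$ and $\alpha$ do not determine the universality class. They are consistent with the value $1/\nu\approx0.666$ measured at $\alpha=1$ in [ZLHFD], but not with the conclusion drawn there that $\nu=1$ for all $\alpha>1$.

We do not prove that $\gamma$ and $\nu$ exist as limits, and our $\alpha_0-1$ is very small. For $\alpha\ge1$ our infinite volume upper bound on the Green's function does not match the lower bound.

The following heuristic guides the proof but is not used in it. Suppose that on scale $e^t$ the walk looks like a rod, and let $g$ be the rate of jumps of that size. Forward jumps open gaps, which lowers the weight of rods of a given length at rate $g$. But at each of its two ends the walk may jump outwards and then run back into the gap. Each end raises the weight at rate $g$. Hence
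$$dg/dt=(1-\alpha)g+g^2+\dots$$
So at $\alpha=1$ the long jumps are marginally *relevant*. The sign agrees with the continuation to $n=0$ of the one loop coefficient, proportional to $n-1$, known for $n>1$, [Ko, GK]. The difficulty is to exclude a return to small $g$ after the flow has passed through strong coupling, where we have no description of the walk.

Section 1 defines the model and proves two a priori inequalities. Section 2 defines a running coupling constant as a sum over walks. Section 3, the core of the paper, shows that it is bounded away from zero on all scales. Sections 4 and 5 derive statements 1–3, and Section 6 proves statement 4.

Lemma 1.2 is the Simon–Lieb argument [Si, L], averaged over the radius as Bäumler and Berger [BB] did for percolation. The study of the critical model with a cutoff on the steps follows Hutchcroft [Hu2]. For $\alpha<1$, the percolation analogues of Theorems 4.2 and 4.3 are in [Hu1].

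## 1.1 Definitions, model

Fix $K\ge1$ and $0<\alpha\le2$. Let $J$ be an even function on $\mathbb Z\setminus\{0\}$ with
$$|u|^{1+\alpha}J(u)\ge 1/K,\qquad \big||u|^{1+\alpha}J(u)-1\big|\le K/|u|. \tag{1.1}$$
Up to normalization this includes the pure power, the lattice fractional Laplacian, and the kernels simulated in [SDE, ZLHFD].

A *walk* is a sequence $\omega=(\omega_0,\dots,\omega_n)$ of distinct integers with $\omega_0=0$ and $n\ge0$. Its weight is
$$m(\omega)=z^n\prod_{k=1}^nJ(\omega_k-\omega_{k-1}).$$
We write $m[\cdots]$ for the total weight of the walks satisfying the conditions in brackets. Define
$$x(\omega)=\omega_n,\quad M(\omega)=\max_k\omega_k,\quad a(\omega)=-\min_k\omega_k,\quad b(\omega)=M(\omega)-x(\omega).$$
The *width* is $w=a+x+b$. The *drop* is $\Delta(\omega)=\max_{k\le l}(\omega_k-\omega_l)$, so that $a\le\Delta\le w$. Let $\omega^*$ be the walk with the same steps in the opposite order. The map $\omega\mapsto\omega^*$ preserves $m,x,w,\Delta$ and exchanges $a$ and $b$.

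Let $c_nz^n$ be the weight of the $n$-step walks, and let $\mathbf P_n$ be the normalized weight on them. The sequence $c_n$ is submultiplicative. With $z_c=1/\inf c_n^{1/n}$ we have
$$c_nz_c^n\ge1,\qquad 1\le z_c\sum_uJ(u)\le2. \tag{1.2}$$
The last inequality comes from walks with only positive steps. Until Section 6 we take $z_c/2\le z\le z_c$. Put
$$G_z(x)=m[x(\omega)=x],\qquad G_z(x;R)=m[x(\omega)=x,\ w\le R],\qquad A(R)=m[w\le R],$$
$$\chi(z)=\sum_xG_z(x),\qquad \xi_p(z)^p=\chi(z)^{-1}\sum_x|x|^pG_z(x).$$
Thus $\chi(z)<\infty$ exactly when $z<z_c$.

Positive constants $c,C$ may change from line to line. They depend only on $K$ when $\alpha\ge1$, and on $K,\alpha$ when $\alpha<1$.

Write $\omega\circ v\circ\omega'$ for the path made of the steps of $\omega$, then the step $v$, then the steps of $\omega'$. Upper bounds will come from cutting walks in this way and dropping the avoidance between the pieces. For lower bounds, call a step *separating* if all sites before it lie strictly to the left of all sites after it. The step $v$ above is separating exactly when $v>b(\omega)+a(\omega')$, and then the path is a walk. A walk with a separating step has $x>0$.

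## 1.2 Two a priori inequalities

**Lemma 1.1.** *$A(R)\le CR^\alpha$ for $R\ge1$.*

*Proof*: Join any number of walks of width at most $R$ by steps $v>2R$. The result is a walk which determines its pieces. For $z<z_c$, finiteness of $\chi$ therefore forces $zA(R)\sum_{v>2R}J(v)<1$. Since $A(R)$ is a polynomial in $z$, the bound extends to $z_c$. ∎

For an integer $X\ge1$, an *$X$-exit* is a walk with $|\omega_k|<X$ for $k<n$ and $|\omega_n|\ge X$. Let $\varphi(X)$ be the weight of the $X$-exits, and $\varphi_r(X)$ the weight of those whose last step has size at most $r$. Every walk is a string of translated $X$-exits followed by a walk of width at most $2X$. Hence
$$\chi(z)\le 2A(2X)\quad\text{if }\varphi(X)\le\tfrac12. \tag{1.3}$$
Let $L(z)$ be the least $X$ with $\varphi(X)\le\frac12$. Then $L(z_c)=\infty$ by (1.3). For $z<z_c$ it is finite, because $\varphi(X)\le m[w\ge X]\to0$.

**Lemma 1.2.** *For $1\le r\le\infty$,*
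$$\frac12\sum_{X<X'\le2X}\varphi_r(X')\le z\sum_{1\le u\le r}\min(u,X)J(u)\;m[w\le4X,\ b<u,\ x>X-u]. \tag{1.4}$$
*If $r=\infty$ and $2X<L(z)$, the left side is at least $X/4$.*

*Proof*: Half of the weight comes from exits to the right. Such an exit is a walk $\omega$ of width at most $4X$ followed by a step $u$, with $M(\omega)<X'\le x(\omega)+u$. This forces $b<u$ and $x>X-u$, and it allows at most $\min(u,X)$ values of $X'$. The last claim follows from the definition of $L(z)$. ∎

## 2. DECORATIONS AND THE RUNNING COUPLING CONSTANT

In Sections 2 and 3, $B$ is a large integer depending only on $K$, and *constants do not depend on $B$*. Put
$$y_i=B^i,\qquad T=\log B+2K,\qquad\theta=B^{-4},\qquad\alpha_1=1+\theta^2/\log B.$$
We assume $1\le\alpha\le\alpha_1$, so that $\beta=(\alpha-1)\log B\le\theta^2$.

### 2.1 Decorations

A *decoration of level $i\ge0$* is a pair $(\sigma,v)$, consisting of a walk and an integer, with
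$$x(\sigma)\ge0,\qquad w(\sigma)\le y_{i+3},\qquad\max\big(y_{i+2},\,M(\sigma)+y_i\big)<v\le y_{i+3}.$$
Its weight is $zJ(v)m(\sigma)$. It is *sharp* if $b(\sigma)\le y_i$. The *running coupling constant* $g_i$ is the total weight of the decorations of level $i$, and $g_i'\le g_i$ is the weight of the sharp ones.

A walk is *$i$-leaping* if it has the form $\omega'\circ v\circ\omega''$ with $M(\omega')\le y_i$, $v>y_{i+2}$ and $a(\omega'')\le y_i$.

**Lemma 2.1.** *Let $b(\omega)\le y_i$ and let $(\sigma,v)$ be a decoration of level $i$. Then $\hat\omega=\omega\circ v\circ(-\sigma)$ is a walk, and it determines $(i,\omega,\sigma,v)$. Moreover*
$$0\le x(\hat\omega)-x(\omega)\le y_{i+3},\qquad a(\hat\omega)=a(\omega),\qquad b(\hat\omega)\le y_{i+3},$$
$$w(\hat\omega)\le w(\omega)+2y_{i+3},\qquad\Delta(\hat\omega)\le\max(\Delta(\omega),y_{i+3}).$$
*If the decoration is sharp, then $\hat\omega^*$ is $i$-leaping.*

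*Proof*: Since $a(-\sigma)=M(\sigma)$, the step $v$ is separating. Since $x(-\sigma)\le0$, it is the last separating step of $\hat\omega$. This identifies $\omega,v,\sigma$, and the size of $v$ identifies $i$.

The displayed relations follow from the separation, from $0\le x(\sigma)<v$, and from $w(\sigma)\le y_{i+3}$. Finally $\hat\omega^*=(-\sigma)^*\circ v\circ\omega^*$, where $M((-\sigma)^*)=b(\sigma)$ and $a(\omega^*)=b(\omega)$. ∎

### 2.2 Record steps

The $k$-th step $u$ of a walk is a *record step* if its *gain* $\omega_k-\max_{l<k}\omega_l$ is positive. A gain is at most $u$, and the gains add up to $M(\omega)$. A record step is *exceptional* if, for some $i$ with $u\le y_i$, the part of the walk after it is $i$-leaping.

**Lemma 2.2.** *In every walk, the gains of the exceptional steps add up to at most $4B^{-2}w$.*

*Proof*: The function $f(k)=\min_{l\ge k}\omega_l$ is nondecreasing, with total increase at most $w$. Let step $k$ be exceptional with index $i$, and let $k'>k$ be the time of the associated step $v$. The record steps at times in $[k,k')$ have total gain at most $2y_i$. On the other hand
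$$f(k')-f(k)\ge(\omega_{k'}-y_i)-\omega_{k'-1}=v-y_i\ge B^2y_i/2.$$
Apply this to the first exceptional step, then to the first one at a time $\ge k'$, and so on. The resulting time intervals are disjoint and contain all the exceptional steps. ∎

### 2.3 Sums over scales

Fix $j\ge0$ and put
$$\tau=zTy_j^{1-\alpha}/\theta,\qquad\psi_i=e^{\beta(j-i+1)},\qquad H(R)=m[x\ge0,\ b\le y_j,\ w\le R].$$
By (1.1), for $i\ge0$,
$$z\sum_{y_{i-1}<u\le y_i}uJ(u)\le zTy_{i-1}^{1-\alpha}=\tau\theta\psi_i. \tag{2.1}$$

**Lemma 2.3.** *Suppose $F_0,\dots,F_j\ge0$ satisfy $\theta\sum_{i\le k}F_i\le2F_{k+3}$ for $0\le k\le j-3$. Then for these $k$*
$$\theta\sum_{i\le j-3}(\psi_i-1)F_i\le C\theta F_j,\qquad\theta\sum_{i\le k}\psi_iF_i\le C\theta^{-1}e^{-\theta(j-k)/16}F_j.$$

*Proof*: Let $S_k=\sum_{i\le k}F_i$. Then $S_{k+3}\ge(1+\theta/2)S_k$ and $\theta S_{j-3}\le2F_j$. So $\theta S_k\le Ce^{-\theta(j-k)/8}F_j$ for $k\le j-3$.

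Since $\psi_i-1\le\beta\sum_{k=i}^j\psi_k$, the first sum is at most
$$\beta\sum_{k\le j}\psi_k\,\theta S_{\min(k,j-3)}\le C\beta\theta^{-1}F_j\le C\theta F_j.$$
For the second sum use $F_i\le S_i$ and $\beta\le\theta/16$. ∎

**Lemma 2.4.** *Suppose $g_i\ge\theta$ for $i\le j-3$. Let $X\ge y_{j+2}$ and $0\le k\le j-3$. Then for $r=y_k$ the right side of (1.4) is at most*
$$\tau H(5X)\min\big(2,\ C\theta^{-1}e^{-\theta(j-k)/16}\big).$$

*Proof*: Let $F_i=m[x\ge0,\ b\le y_i,\ w\le4X+4y_i]$. By (2.1) the right side of (1.4) is at most $\tau\theta\sum_{i\le k}\psi_iF_i$. Lemma 2.1 gives $\theta\sum_{i\le l}F_i\le F_{l+3}$ for all $l\le j-3$. Also $F_j\le H(5X)$. Now apply Lemma 2.3. ∎

## 3. THE COUPLING CONSTANT IS BOUNDED BELOW ON ALL SCALES

**Theorem 3.1.** *Let $B$ be sufficiently large depending on $K$, and let $1\le\alpha\le\alpha_1$. Then $g_j+g_j'\ge2\theta$, and hence $g_j\ge\theta$, for every $j\ge0$ with $y_{j+3}\le L(z)$.*

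We argue by contradiction. Throughout this section $j$ is the first level, possibly $0$, at which the conclusion fails. Thus
$$g_i+g_i'\ge2\theta\quad(i<j),\qquad g_j+g_j'<2\theta,\qquad y_{j+3}\le L(z). \tag{3.1}$$
Put
$$y=y_j,\qquad W=y_{j+3}/8,\qquad\lambda_1=6T/W,\qquad\lambda_2=1/y_{j+2}.$$
We always take $\lambda_1\le\lambda\le\lambda_2$, so that $\lambda y\le B^{-2}$.

Call a positive step *short* if $u\le y_{j-3}$, and *long* otherwise. If $j\le2$ there are no short steps. The function $t^{1-\alpha}$ changes by a factor of at most $e^{6\beta}\le1+B^{-2}$ on $[y_{j-3},y_{j+3}]$. In particular
$$\sum_{u\ \rm long}\min(u,W)J(u)\le CTW^{1-\alpha}. \tag{3.2}$$

**Lemma 3.2.** *We have*
$$Z':=\sum_{\Delta\le W,\ M>W}m\,e^{-\lambda M}\le CB^{-6}W^\alpha,\qquad Z:=\sum_{\Delta\le W}m\,e^{-\lambda M}\le C\theta W^\alpha, \tag{3.3}$$
$$H(R)\ge cR/\tau\qquad\text{for }5y_{j+2}\le R\le W. \tag{3.4}$$

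*Proof*: At least half of the weight $A(2W)$ comes from walks with $x\ge0$. Each of these forms a decoration of level $j$ with every $v\in(4W,8W]$. Since $g_j<2\theta$, we get $A(2W)\le C\theta W^\alpha$.

If $\Delta\le W$ then $w\le M+W$. So $Z\le A(2W)+Z'$, and by Lemma 1.1
$$Z'\le\sum_{k\ge1}A((k+2)W)e^{-6Tk}\le CB^{-6}W^\alpha.$$

For (3.4), use Lemma 1.2 with $X=\lfloor R/5\rfloor$. Bound the short steps by Lemma 2.4 and the long ones by (3.2). This gives
$$X/4\le2\tau H(5X)+C\theta TW.$$
Since $W\le BX$, the last term is at most $X/8$. ∎

Now consider the class of walks
$$\mathcal C=\{x\ge0,\ b\le y,\ \Delta\le W\}$$
and its subclass $\mathcal C_0$ on which $a\le y$. The latter is invariant under $\omega\mapsto\omega^*$. We call $m(\omega)e^{-\lambda x(\omega)}$ the *tilted weight*. Let $U(\lambda)$ and $U_0(\lambda)$ be the tilted weights of $\mathcal C$ and $\mathcal C_0$. By Lemma 1.1 they are finite and differentiable for $\lambda>0$.

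**Lemma 3.3.**
$$-\frac{U'}{U}\le\tau\Big[(1+CB^{-2})U-\frac{U_0^2}{4U}\Big]+CB^{-2}W. \tag{3.5}$$

*Remark*: Without the negative term, (3.5) would only express that the coupling is marginal. That term plays the role of $+g^2$ in the flow equation. This is why the coefficient of $U$ has to be tracked exactly.

*Proof*: We have $-U'=\sum_{\mathcal C}x\,m\,e^{-\lambda x}$, and $x$ is at most the sum of the gains. Write $\omega=\omega'\circ u\circ\omega''$ at a record step of $\omega\in\mathcal C$. Both pieces have $\Delta\le W$. Also $b(\omega')<u$ and $b(\omega'')=b(\omega)$. We divide the record steps into four kinds.

(i) *Exceptional steps.* By Lemma 2.2 their total gain is at most $4B^{-2}(W+y+x)$.

(ii) *Short steps with $x(\omega')<0$ or $x(\omega'')<0$.* In the first case the step lands below $y$. In the second it lands above $M-y$, so the previous maximum exceeds $M-2y$. The total gain is at most $3y\le CB^{-2}W$.

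(iii) *Long steps.* If the gain is $t$, then $M(\omega)=M(\omega')+t+M(\omega'')$. Moreover $e^{-\lambda x}\le2e^{-\lambda M}$ and $te^{-\lambda t}\le\min(u,W)$. By (3.2) and (3.3), these steps contribute to $-U'$ at most
$$CTW^{1-\alpha}Z^2\le CT\theta^2W^{1+\alpha}.$$
By (3.4), $U\ge e^{-5}H(5y_{j+2})\ge c\theta W^\alpha/(TB)$. So the contribution is at most $CT^2B\theta WU\le CB^{-2}WU$.

(iv) *The remaining steps.* Here both pieces lie in $\mathcal C$. Let $F_i$ and $F_i^0$ be the tilted weights of the walks with $b\le y_i$ in $\mathcal C$ and in $\mathcal C_0$. Let $D_i\le U$ be the tilted weight of the walks in $\mathcal C$ that are $l$-leaping for some $l\ge i$. By (2.1) these steps contribute at most
$$\tau\theta\sum_{i\le j-3}\psi_iF_i\,(U-D_i). \tag{3.6}$$

It remains to bound (3.6). Put $p=e^{-\lambda y}$. By Lemma 2.1, attaching a decoration of level $i\le j-3$ preserves both $\mathcal C_0$ and $\mathcal C\setminus\mathcal C_0$, and increases $x$ by at most $y$. Hence for $k\le j-3$
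$$p\sum_{i\le k}g_iF_i^0\le F^0_{k+3},\qquad p\sum_{i\le k}g_i(F_i-F_i^0)\le F_{k+3}-F^0_{k+3}. \tag{3.7}$$
Attaching sharp decorations to walks of $\mathcal C_0$ and then applying $*$, we also get
$$D_i\ge p\sum_{l=i}^{j-3}g_l'F_l^0. \tag{3.8}$$
By (3.7) and Lemma 2.3, replacing $\psi_i$ by $1$ in (3.6) costs at most $C\tau\theta U^2$.

From now on sums run over $0\le i\le j-3$. Let $s=p\sum_i\min(g_i',\theta)F_i^0$. By (3.1), $g_i\ge2\theta-\min(g_i',\theta)$. Since $F_j=U$ and $F_j^0=U_0$, (3.7) gives
$$s\le U_0,\qquad p\theta\sum_iF_i^0\le\tfrac12(U_0+s),\qquad p\theta\sum_i(F_i-F_i^0)\le U-U_0.$$
By (3.8), $p\theta\sum_iF_iD_i$ dominates the terms with $i\le l$ in the expansion of $s^2$. It is therefore at least $s^2/2$. Altogether
$$p\theta\sum_iF_i(U-D_i)\le U^2-\tfrac12\big[U(U_0-s)+s^2\big]\le U^2-\tfrac12\big[(U_0-s)^2+s^2\big]\le U^2-\tfrac14U_0^2.$$
Adding the four contributions, we obtain
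$$(1-4B^{-2})(-U')\le\tau\big[p^{-1}(U^2-\tfrac14U_0^2)+C\theta U^2\big]+CB^{-2}WU.$$
Since $p^{-1}\le1+2B^{-2}$, this implies (3.5). ∎

Define
$$I=\tau\int_{\lambda_1}^{\lambda_2}U\,d\lambda,\qquad I_0=\tau\int_{\lambda_1}^{\lambda_2}U_0\,d\lambda,\qquad P=\frac T\theta g_j',\qquad Q=\frac T\theta(g_j-g_j').$$
By (3.1), $P+Q/2<T$.

**Lemma 3.4.** *$I\le P+1$ and $I_0+Q\ge cT$.*

*Proof*: By (3.3), the walks of $\mathcal C$ with $M>W$ contribute at most $C\tau\lambda_2B^{-6}W^\alpha\le CT/B$ to $I$.

Let $\sigma\in\mathcal C$ have $M\le W$, and put $\bar x=\max(x(\sigma),y_{j+2})\le W$. Then
$$\int_{\lambda_1}^{\lambda_2}e^{-\lambda x(\sigma)}d\lambda\le\frac1{\bar x}-\frac1{8W}.$$
Indeed, if $x\le y_{j+2}$ the integral is at most $\lambda_2-\lambda_1$. Otherwise it is at most $e^{-x/W}/x\le1/x-1/(2W)$.

Every $v\in(\bar x+2y,8W]$ makes $(\sigma,v)$ a sharp decoration of level $j$. By (1.1), the sum of $J(v)$ over these $v$ is at least
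$$(1-CB^{-2})\,y^{1-\alpha}\Big(\frac1{\bar x}-\frac1{8W}\Big).$$
Summing over $\sigma$ gives $I\le(1+CB^{-2})P+CT/B\le P+1$.

Next write $H=H_0+H_1$, according as $a\le y$ or $a>y$. If $2y_{j+2}\le v\le8W$ and $\sigma$ is counted in $H_1(v/2)$, then $(\sigma^*,v)$ is a decoration of level $j$ which is not sharp. Also $U_0(\lambda)\ge e^{-1}H_0(1/\lambda)$. Therefore
$$Q\ge c\tau\int_{y_{j+2}}^WH_1(R)\frac{dR}{R^2},\qquad I_0\ge c\tau\int_{y_{j+2}}^{1/\lambda_1}H_0(R)\frac{dR}{R^2}.$$
Add these and use (3.4) on $[5y_{j+2},1/\lambda_1]$. The ratio of the endpoints of this interval is $B/(240T)$, so the sum is at least $cT$. ∎

*Proof of Theorem 3.1*: By (3.4), $U(\lambda_1)\ge e^{-1}H(1/\lambda_1)\ge c/(\tau\lambda_1)$. Since $U$ is decreasing and $I\le T+1$, we have $U(\lambda_2)\le CT/(\tau\lambda_2)$. Also $\lambda_2/\lambda_1=B/(48T)$.

Integrate (3.5) over $[\lambda_1,\lambda_2]$ and apply the Cauchy–Schwarz inequality to the negative term. We get
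$$T-C\log T\le\log\frac{U(\lambda_1)}{U(\lambda_2)}\le I-\frac{I_0^2}{4I}+1.$$
Since $I\le T-Q/2+1$, this gives
$$\frac Q2+\frac{I_0^2}{4(T+1)}\le C\log T.$$
Hence $I_0+Q\le C\sqrt{T\log T}$. For large $B$ this contradicts Lemma 3.4. ∎

## 4. THE GREEN'S FUNCTION AND THE CORRELATION LENGTH

From now on $B$ is fixed, constants may depend on it, and $0<\alpha\le\alpha_1$. An *$r$-walk* is a walk whose steps all have size at most $r$. Let $\chi_r$ be the weight of the $r$-walks at $z=z_c$.

**Proposition 4.1.**

*(a) $cR^\alpha\le A(R)\le CR^\alpha$ for $1\le R\le L(z)$.*

*(b) Let $z=z_c$ and $r\ge1$. Then $cr^\alpha\le\chi_r\le Cr^\alpha$, and the $r$-walks with $w\ge tr$ have weight at most $Cr^\alpha e^{-ct}$.*

*Proof*: (a) The upper bound is Lemma 1.1. Since $A\ge1$, we may assume that $R$ is large. If $\alpha<1$, Lemma 1.2 with $X=\lfloor R/4\rfloor$ gives $X/4\le CA(R)X^{1-\alpha}$. If $\alpha\ge1$, take the largest $j$ with $y_{j+3}\le R$. Theorem 3.1 gives $\theta\le g_j\le CA(R)y_{j+2}^{-\alpha}$.

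(b) The lower bound holds because $\chi_r\ge A(r)$. We claim that the right side of (1.4) is at most $X/4$ for some $X\le Cr$.

If $\alpha<1$ it is at most $CX^\alpha r^{1-\alpha}$, and the claim follows. If $\alpha\ge1$, let $k$ be least with $y_k\ge r$, and put $j=k+l$, $X=y_{j+2}$. Theorem 3.1 and Lemmas 2.4 and 1.1 give the bound $Ce^{-\theta l/16}X$. Take $l$ to be a large constant.

It follows that $\varphi_r(X')\le\frac12$ for some $X'\le Cr$. The $r$-walks that decompose into $k$ exits and a remainder then have weight at most $2^{-k}A(2X')$, and width at most $C(k+1)r$. This gives both upper bounds. ∎

**Theorem 4.2.** *Let $0<\alpha\le\alpha_1$. For $x\ne0$ and $\Lambda\ge2$,*
$$c|x|^{\alpha-1}\le G_{z_c}(x;\Lambda|x|)\le C_\Lambda|x|^{\alpha-1}.$$
*In particular $G_{z_c}(x)\ge c|x|^{\alpha-1}$. If $\alpha<1$, then also $G_{z_c}(x)\le C|x|^{\alpha-1}$.*

*Proof*: Let $x>0$. Join two walks of width at most $x/8$ by the step that makes the total displacement $x$. This step lies in $[3x/4,5x/4]$. So it is separating, and it is the unique largest step. Hence, for every $z$,
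$$G_z(x;2x)\ge cA(x/8)^2x^{-1-\alpha}. \tag{4.1}$$
The lower bound follows from Proposition 4.1(a).

For $r=1,2,4,\dots$ consider the walks from $0$ to $x$ whose largest step has size in $(r/2,r]$. Cut at such a step. The two remaining $r$-walks determine the step, and their widths add up to at least $x-r$. By Proposition 4.1(b), the walks considered have weight at most
$$Cr^{\alpha-1}e^{-cx/r}. \tag{4.2}$$
Sum over $r\le2\Lambda x$, or over all $r$ if $\alpha<1$. ∎

**Theorem 4.3.** *Let $0<p<\alpha\le\alpha_1$. For $z_c/2\le z<z_c$,*
$$c_p\,\chi(z)^{1/\alpha}\le\xi_p(z)\le C_p\,\chi(z)^{1/\alpha}.$$

*Proof*: Write $L=L(z)$. By (1.3) and Proposition 4.1(a), $\chi\asymp L^\alpha$. Summing (4.1) over $8L\le x\le16L$ gives $\xi_p\ge c_pL$.

For the upper bound, the sum of $m|x|^p$ over the $L$-exits is at most
$$(3L)^p\varphi(L)+zA(2L)\sum_{|u|>2L}(2|u|)^pJ(u)\le C_pL^p.$$
Decompose a walk into $k$ exits and a remainder. Using $|x_0+\dots+x_k|^p\le(k+1)^p\sum_i|x_i|^p$, we get
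$$\sum_x|x|^pG_z(x)\le C_pL^pA(2L)\sum_{k\ge0}(k+1)^{p+1}2^{-k}\le C_pL^{p+\alpha}.\qquad∎$$

## 5. ANOMALOUS EXPONENTS AND THE END-TO-END DISTANCE

**Theorem 5.1.** *Let $\frac12<\alpha\le\alpha_1$. There is a $\kappa\in(0,\alpha/2)$, depending only on $K$ when $\alpha\ge1$, such that:*

*(a) $\chi(z)\ge c(z_c-z)^{-\alpha/(\alpha-\kappa)}$;*

*(b) $\mathbf P_n(|\omega_n|\ge n^\nu)\to1$ as $n\to\infty$, for every $\nu<1/(\alpha-\kappa)$;*

*(c) if $1\le\alpha\le1+\kappa/2$, then $G_{z_c}(x)\le C|x|^{C(\alpha-1)}\log(2|x|)$ for $x\ne0$.*

*Remark*: The number $\alpha_0$ of the introduction is $\min(\alpha_1,1+\kappa/2)$, with the $\kappa$ that is valid for $\alpha\ge1$. Then $1/(\alpha-\kappa)>\max(1,1/\alpha)$ for all $\frac12<\alpha\le\alpha_0$.

In the following lemmas $z=z_c$, and the scales $r,Y,R$ are powers of two. Let $E_r$ be the expectation for the normalized weight on $r$-walks. Let $S(\omega)$ be the set of sites of $\omega$, and put
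$$N_r=E_r|S|,\qquad q_r=N_r/\chi_r\asymp N_rr^{-\alpha}.$$
Splitting a walk at a marked site shows that $\chi_r^2q_r$ is the weight of the ordered pairs of $r$-walks that meet only at $0$. In particular $q_r\le1$. Our task is to prove that $q_r$ decays like a power.

Deleting all steps of size larger than $r$ breaks a walk into *$r$-blocks*. Let $r\le R$. On each side of a block of an $R$-walk there is either nothing, or a step of size larger than $r$ and an $R$-walk. Each side thus has weight at most $1+Cr^{-\alpha}\chi_R$. So for $f\ge0$
$$E_R\sum_{r\text{-blocks }\sigma}f(\sigma)\le C(R/r)^\alpha E_rf. \tag{5.1}$$
Taking $f=|S|$ gives a constant $C_1\ge1$ with
$$q_R\le C_1q_r\qquad(r\le R). \tag{5.2}$$

Put $\varepsilon=(2\alpha-1)/8$. Call the scale $Y$ *good* if $r^\varepsilon q_r\le Y^\varepsilon q_Y$ for all $r\le Y$. Given an integer $D\ge1$, a *placed $Y$-walk* is a sample of $E_Y$ translated by an independent uniform point of $[-DY,DY]\cap\mathbb Z$.

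**Lemma 5.2.** *Let $Y$ be good.*

*(a) $E_Y|S|^2\le CN_Y^2$.*

*(b) Let $\mathcal B$ be a set of placed $Y$-walks of probability at least $p$, all with $w\le DY$ and $|S|\ge pN_Y$. Then, with probability at least $cp^8/D$, two independent placed $Y$-walks both lie in $\mathcal B$ and intersect.*

*Proof*: Let $\pi(t)$ be the $E_Y$-expected number of ordered pairs of sites with difference $t$. Let $\ell_r(t)=E_r1_{t\in S}$, and let $J_r$ be the restriction of $J$ to $r/2<|u|\le r$.

If the largest step between two sites has size in $(r/2,r]$, then they lie in one $r$-block. Cutting the block at that step and using (5.1), we get
$$\pi\le N_Y1_{\{0\}}+C\sum_{r\le Y}(Y/r)^\alpha\chi_r\;\ell_r*J_r*\ell_r.$$
We have $\|\ell_r\|_1=N_r$, $\|J_r\|_1\le Cr^{-\alpha}$ and $\|J_r\|_2\le Cr^{-\alpha-1/2}$. Also $N_Y\le CY^\alpha q_1^2$, because $q_1\ge c$. Since $Y$ is good and $2\varepsilon<\alpha-\frac12$,
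$$\|\pi\|_1\le CY^\alpha\sum_{r\le Y}r^\alpha q_r^2\le CN_Y^2,\qquad\|\pi\|_2\le CY^\alpha\sum_{r\le Y}r^{\alpha-1/2}q_r^2\le CN_Y^2Y^{-1/2}.$$
The first bound is (a).

For (b), let $\mathcal I$ be the number of common sites if both walks lie in $\mathcal B$, and $0$ otherwise. Walks of $\mathcal B$ lie in $[-2DY,2DY]$, so by the Cauchy–Schwarz inequality
$$E\mathcal I=\sum_x\Pr(\mathcal B,\ x\in S)^2\ge\frac{(p^2N_Y)^2}{5DY}.$$
For a placed walk, $\Pr(x,x+t\in S)$ is at most $\pi(t)/(DY)$, and its sum over $x$ is $\pi(t)$. So $E\mathcal I^2\le\|\pi\|_2^2/(DY)$. Now use $\Pr(\mathcal I>0)\ge(E\mathcal I)^2/E\mathcal I^2$. ∎

**Lemma 5.3.** *For every $\delta>0$ there is a $k_\delta$ such that $q_R\le\delta q_r$ whenever $[r,R]$ contains at least $k_\delta$ good scales.*

*Proof*: Suppose $q_R>\delta q_r$. Let $\mathcal P$ be the set of ordered pairs of $R$-walks whose first $r$-blocks meet only at $0$. Its weight is at most
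$$\chi_r^2q_r(1+Cr^{-\alpha}\chi_R)^2\le C\chi_R^2q_r. \tag{5.3}$$
Let $Y$ be good, with $Y/r$ and $R/Y$ larger than a suitable constant $C_\delta$. By (5.2), $q_R\ge\delta q_Y/C_1$ and $q_Y\ge\delta q_r/C_1$. We will construct a subset of $\mathcal P$, of weight at least $c_\delta\chi_R^2q_r$, on which the two walks intersect at scale $Y$.

*Step 1.* We have $N_R\ge c\delta(R/Y)^\alpha N_Y$. Call a $Y$-walk *thick* if $|S|\ge\delta'N_Y$. If $\delta'$ is a small multiple of $\delta$, then by (5.1) the $Y$-blocks that are not thick contribute at most $N_R/2$ to $N_R$. By the Cauchy–Schwarz inequality, (5.1) and Lemma 5.2(a), the expected number of thick $Y$-blocks is at least $c_\delta(R/Y)^\alpha$.

The expected number of $Y'$-blocks is at most $C(R/Y')^\alpha$. Take $Y'/Y$ to be a large constant depending on $\delta$. Consider pairs of successive thick $Y$-blocks that lie in one $Y'$-block and contain no endpoint of the walk. Their expected number is still at least $c_\delta(R/Y)^\alpha$.

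Such a pair $\sigma,\sigma_0$ splits the walk into four disjoint pieces $\omega^-,\sigma,\sigma_0,\omega^+$ and three connectors. The outer connectors are single steps of size larger than $Y$. The middle one is a step of size in $(Y,Y']$, or two such steps with a $Y'$-walk between them. By Proposition 4.1(b), the connectors with displacement $t$ have weight at most $C_\delta Y^{-1-\alpha}(1+|t|/Y)^{-1-\alpha}$. Therefore
$$\sum_{t_1,t_2,t_3}\Pi(t_1,t_2,t_3)\prod_{l=1}^3Y^{-1}(1+|t_l|/Y)^{-1-\alpha}\ge c_\delta. \tag{5.4}$$
Here $\Pi$ is the probability that four independent pieces with laws $E_R,E_Y,E_Y,E_R$, positioned by the displacements $t_l$, are disjoint, with $\sigma$ and $\sigma_0$ thick.

For large $D=D_\delta$, (5.4) remains true when the $|t_l|$ and the widths of $\sigma,\sigma_0$ are restricted to be at most $DY/3$. Now start $\sigma_0$ at $0$. Put the end of $\omega^-$, the start of $\sigma$ and the start of $\omega^+$ at independent uniform points of $[-DY,DY]$. Let $\mathcal G$ be the event that the four pieces are disjoint and that $\sigma,\sigma_0$ are thick, of width at most $DY$. The restricted form of (5.4) gives $\Pr(\mathcal G)\ge c_\delta$.

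*Step 2.* Let $\sigma'$ be an independent copy of the placed walk $\sigma$. On a set of $(\omega^-,\sigma_0,\omega^+)$ of probability at least $c_\delta$, the conditional probability of $\mathcal G$ is at least $c_\delta$. Apply Lemma 5.2(b) conditionally. With probability at least $c_\delta$, the event $\mathcal G$ holds both for $\sigma$ and for $\sigma'$, and $\sigma$ intersects $\sigma'$.

Join $\omega^-,\sigma,\sigma_0,\sigma',\omega^+$ in this order by four steps, called *links*. Their sizes are at most $3DY\le R$. We discard two events, while keeping probability at least $c_\delta$.

* Some link has size at most $\zeta Y$. This has probability at most $C\zeta$. We take $\zeta=\zeta_\delta$ to be a small power of two.
* One of $\sigma,\sigma_0,\sigma'$ has more than $k$ steps of size larger than $\zeta Y$. By (5.1) this has probability at most $C\zeta^{-\alpha}/k$. We take $k$ large depending on $\delta$.

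We may assume $\zeta Y\ge r$.

*Step 3.* Mark a site of $\sigma_0$, translate it to $0$, and read the joined path backwards and forwards from it. This gives two self-avoiding $R$-walks $\gamma^-,\gamma^+$. Apart from $0$, they meet exactly on the nonempty set $\sigma\cap\sigma'$. Their first $r$-blocks lie in $\sigma_0$, so the pair belongs to $\mathcal P$.

The pair, together with the choice of its four links, determines all the data. So each pair arises at most $(2k+2)^4$ times. The weight of the pairs obtained is therefore at least
$$c_\delta\,\chi_R^2\chi_Y^3\,\big(Y\cdot Y^{-1-\alpha}\big)^4N_Y\ge c_\delta\chi_R^2q_Y\ge c_\delta\chi_R^2q_r.$$

Follow $\gamma^+$ until it first hits $\gamma^-\setminus\{0\}$. Its largest step up to then has size in $(\zeta Y,3DY]$. So a given pair arises from at most $C_\delta$ scales $Y$. Comparison with (5.3) bounds the number of good scales in $[r,R]$ by a constant depending on $\delta$. ∎

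**Lemma 5.4.** *There is a $\kappa\in(0,\alpha/2)$ with $N_R\le CR^{\alpha-\kappa}$ for all $R$.*

*Proof*: Let $R=2^n$. We may assume $q_R\ge R^{-\varepsilon/2}$. The running maximum of $r^\varepsilon q_r$ increases only at good scales, each time by a factor of at most $2^\varepsilon C_1$. So there are at least $c_2n$ good scales up to $R$, for a constant $c_2>0$.

Put $\delta=(2C_1)^{-4/c_2}$ and fix an integer $l\ge2k_\delta/c_2$. Divide the range $[0,n]$ of exponents into intervals of length $l$, the last one possibly shorter. At least $c_2n/(4l)-k_\delta$ of them contain $k_\delta$ or more good scales. Use Lemma 5.3 on these intervals and (5.2) on the others. This gives
$$q_R\le C_1^{n/l+1}\delta^{c_2n/(4l)-k_\delta}\le C2^{-n/l}.$$
Take $\kappa=\min(\varepsilon/2,1/l)$. ∎

**Lemma 5.5.** *Let $\rho=\alpha-\kappa$. For all real $r\ge1$, the $r$-walks with $n$ steps have weight at most $Cr^\alpha\exp(-cnr^{-\rho})$.*

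*Proof*: Let $r_i=\Gamma^i$, where $\Gamma$ is a large power of two. For $h>0$ put
$$f=e^{h|S|}-1,\qquad t_i=E_{r_i}f,\qquad s_i=t_i-hN_{r_i}.$$
For an $r_{i+1}$-walk we have $e^{h|S|}=\prod_\sigma(1+f(\sigma))$, the product being over its $r_i$-blocks. Expand the product.

By (5.1), applied to $f-h|S|$, the linear terms contribute at most $C\Gamma^\alpha s_i$ to $s_{i+1}$. In a term of order $k\ge2$, cut before and after each of the $k$ chosen blocks. Each chosen block has weight $\chi_{r_i}t_i$. Each of the $k-1$ stretches between them has weight at most $C_\Gamma r_i^{-\alpha}$, and each of the two outer stretches at most $C_\Gamma$. So these terms have expectation at most $(C_\Gamma t_i)^k$. For small $t_i$ we obtain
$$s_{i+1}\le C\Gamma^\alpha s_i+C_\Gamma t_i^2.$$

Since $2\rho>\alpha$, we can fix $\Gamma$ with $C\Gamma^\alpha\le\Gamma^{2\rho}/2$. The $1$-walks are straight, and $z_cJ(1)\le1-c$ by (1.2). So $s_0\le Ch^2$ for small $h$.

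We claim that $s_i\le C_2(hr_i^\rho)^2$ as long as $hr_i^\rho\le c_3$, where $C_2$ is large and then $c_3\le1/C_2$ is small. Indeed, the claim for $i$ and Lemma 5.4 give $t_i\le Chr_i^\rho$, with $C$ independent of $C_2$. The recursion then gives the claim for $i+1$.

Thus $E_{r_i}\exp(c_3r_i^{-\rho}|S|)\le C$. Apply Markov's inequality at the least $r_i\ge r$. ∎

*Proof of Theorem 5.1*:

(a) Write $z=z_ce^{-h}$ and choose $r\asymp h^{-1/\rho}$. By Jensen's inequality and Lemma 5.4,
$$\chi(z)\ge\chi_re^{-hN_r}\ge ch^{-\alpha/\rho}.$$

(b) Let $0<\nu<\nu'<1/\rho$. By (1.2), the $\mathbf P_n$-probability of a set is at most its weight at $z_c$. By Lemma 5.5, the probability that all steps have size at most $n^{\nu'}$ tends to zero.

For a power of two $r>n^{\nu'}$, consider the $n$-step walks with $|x|<n^\nu$ whose largest step has size in $(r/2,r]$. Those with $w>r\log^2r$ have probability at most $Cr^\alpha e^{-c\log^2r}$.

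Cut the others at their first largest step, as $\omega'\circ u\circ\omega''$. Given the two pieces there are at most $3n^\nu$ values of $u$, and the sum of $J(u)$ over them is at most $Cn^\nu r^{-1-\alpha}$. Now replace $u$ by any $v>2r\log^2r$. This gives an $n$-step walk that determines the pieces, and the sum of $J(v)$ is at least $c(r\log^2r)^{-\alpha}$. The new walks have total probability at most $1$. So the original ones have probability at most $Cn^\nu r^{-1}(\log r)^{2\alpha}$.

The sum of these bounds over $r>n^{\nu'}$ tends to zero.

(c) Let $r>r_0=|x|^{(1+\alpha)/\kappa}$. In a walk from $0$ to $x$ whose largest step has size in $(r/2,r]$, delete such a step. This leaves two disjoint $r$-walks, issuing from $0$ and from $x$. Joining their starting points by the step $x$ shows that these pairs have weight at most $\chi_rN_r/(z_cJ(x))$.

So the scale $r$ contributes at most $C|x|^{1+\alpha}r^{\alpha-1-\kappa}$ to $G_{z_c}(x)$. Using (4.2) for $r\le r_0$, we get $G_{z_c}(x)\le Cr_0^{\alpha-1}\log(2r_0)$. ∎

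## 6. THE SHORT RANGE PHASE

The number $\alpha_0$ depends on $K$. The last theorem shows that this cannot be avoided.

**Theorem 6.1.** *Let $J\ge0$ be any even kernel with $\mu:=\sum_{u\ge2}(u-1)J(u)<J(1)/8$. Then $G_{z_c}(x)\le4$ for all $x$, and*
$$\chi(z)\asymp\xi_1(z)\asymp(z_c-z)^{-1}\qquad\text{as }z\uparrow z_c.$$

*Proof*: Let $0\le z<z_c$. Since $z_cJ(1)\le1$, we have $z\mu<1/8$. The steps that jump strictly over a given site have total weight $2z\mu$.

Let $V(k)=m[a=0,\ x=k]$ and $\bar V=\sup_kV(k)$. For $k\ge1$, the walks from $0$ to $k$ that stay in $[0,k]$ can be concatenated freely, so their weight is at most $1$. Any other walk counted in $V(k)$ has a last step that jumps over $k$, after which it stays on one side of $k$. Cutting at this step and reversing the final part gives
$$\bar V\le1+2z\mu\bar V^2.$$
This excludes $\bar V=2$. Now $\bar V$ is continuous on $[0,z_c)$, since its increments are bounded by those of $\chi$, and it equals $1$ at $z=0$. Hence $\bar V<2$.

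A general walk either stays on one side of $0$ or has a first step that jumps over $0$. With $\chi_+=m[a=0]$ this gives
$$\sup G_z\le2+\tfrac12\sup G_z,\qquad\chi\le2\chi_++\tfrac12\chi.$$
So $G_z\le4$, and by monotone convergence the same holds at $z_c$. Also $\chi_+\ge\chi/4$.

The derivative $(z\chi)'$ is the weight of the pairs of walks that meet only at $0$. It therefore lies between $\chi_+^2$ and $\chi^2$. Integrating the derivative of $1/(z\chi)$ up to $z_c$ gives $\chi\asymp(z_c-z)^{-1}$.

Finally, cutting at a marked step gives $\xi_1\le\chi z\sum_u|u|J(u)$. The bound $G_z\le4$ gives $\xi_1\ge c\chi$ once $\chi$ is large. ∎

**Corollary 6.2.** *Let $1<\alpha\le\alpha_0$, with $\alpha_0$ taken for $K=1$. For $J(u)=|u|^{-1-\alpha}$ the critical Green's function is unbounded, and $\chi$ and $\xi_1$ diverge at least like a power of $(z_c-z)^{-1}$ greater than one. If $J(\pm1)$ alone is multiplied by a large constant, then the critical Green's function is bounded and $\gamma=\nu=1$.*

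*Proof*: Combine Theorems 4.2, 4.3, 5.1 and 6.1. ∎

*Remark*: Since $\zeta(3)-\zeta(4)<1/8$, Theorem 6.1 applies to the pure power for $\alpha\ge3$. So for that kernel the crossover takes place between $\alpha_0$ and $3$. Its exact location remains open.
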